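\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\rest}{\lfloor}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Stop}{Stop}
\DeclareMathOperator{\Tree}{Tree}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Uniform measures and uniform rectifiability in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
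We show that the weak constant density condition implies uniform rectifiability, in all dimensions and codimensions, for an open and dense set of norms on $\R^d$. This set contains every polynomial norm, and in particular the $\ell^p$ norms with $p$ even. Preiss' density theorem holds for the same norms. The proof rests on the stability of the mod $2$ intersection numbers of uniform measures. We also prove Marstrand's density theorem for every norm on $\R^d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\|\cdot\|$ be a norm on $\R^d$. We write $K(x,r)=\{y:\|y-x\|<r\}$, and we reserve $B(x,r)$ for open Euclidean balls. For $\alpha>0$, a non-zero Radon measure $\nu$ is called $\alpha$-uniform for this norm if
$$\nu(K(x,r))=r^\alpha\qquad\text{for all $x\in\supp\nu$ and $r>0$.}$$
Such measures arise as blow-ups of measures $\mu$ whose density $\lim_{r\to0}r^{-\alpha}\mu(K(x,r))$ exists and is positive and finite $\mu$-a.e. For the Euclidean norm, Marstrand \cite{Mar} proved that $\alpha$ must then be an integer, and Preiss \cite{Pr} proved that $\mu$ must be rectifiable. The main step of Preiss' proof says that a uniform measure which is nearly flat at infinity is flat. It uses the scalar product in an essential way, as does the recent shorter proof of Pigati \cite{Pi}.

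For other norms both questions have been largely open. Marstrand's theorem is known for polytope norms when $\alpha\le2$ (Lorent \cite{Lo2}), for all norms in the plane (Del Nin and Merlo \cite{DM}), and for polynomial norms, by the method of Kirchheim and Preiss \cite{KiP}; see also \cite{CT}. Rectifiability is known for all norms when $\alpha=1$ (Bate \cite{Ba}), and for locally $2$-uniform measures in $\ell^\infty(\R^3)$ (Lorent \cite{Lo1}). Preiss' own results cover norms very close to a Euclidean one. See \cite{CGTW} for ellipsoids which vary with the point, and \cite{Wi} for sets of unit Hausdorff density in strictly convex spaces. In general metric spaces, existence of the density does not imply rectifiability \cite{Ba}.

We now describe the quantitative form of the problem. A measure $\mu$ is $n$-dimensional AD-regular if
$$c_1^{-1}r^n\le\mu(B(x,r))\le c_1r^n\qquad\text{for all $x\in\supp\mu$ and $r>0$.}$$
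It is uniformly rectifiable if, in addition, there are $\theta,M>0$ such that a portion of mass at least $\theta r^n$ of each of these balls lies on an $M$-Lipschitz image of an $n$-dimensional ball of radius $r$. If rotated $M$-Lipschitz graphs can be used instead, $\mu$ has big pieces of Lipschitz graphs. These notions do not depend on the norm.

Given a closed set $A\subset\R^d$, let $G_A(\ve)$ be the set of pairs $(x,r)\in A\times(0,\infty)$ for which some Radon measure $\sigma$ supported in $A$ satisfies
$$|\sigma(K(y,t))-t^n|\le\ve r^n\qquad\text{for all $y\in A\cap K(x,r)$ and $0<t<r$.}$$
We say that $\mu$ satisfies WCD($\ve$) if, for $A=\supp\mu$, the complement of $G_A(\ve)$ is a Carleson set, that is,
$$\int_0^R\int_{B(x,R)}\chi_{G_A(\ve)^c}(y,r)\,d\mu(y)\,\frac{dr}r\le CR^n\qquad\text{for all $x\in A$ and $R>0$.}$$
The weak constant density condition (WCD) asks that this hold for every $\ve>0$. The original definition of David and Semmes also requires $\sigma$ to be AD-regular, which we will not need.

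For the Euclidean norm, uniform rectifiability implies the WCD \cite{DS1}. The converse is due to David and Semmes \cite{DS2} for $n=1,2,d-1$, and to Tolsa \cite{To} for all $n$. Tolsa's proof uses the rigidity theorem of Preiss mentioned above. His result has been applied to other density conditions in \cite{CGLT} and \cite{AH}, and a parabolic counterpart appears in \cite{MMP}. Krandel \cite{Kr} showed that uniformly rectifiable metric spaces satisfy the WCD.

In this paper we extend Tolsa's theorem to an open and dense set of norms. A norm is called \emph{polynomial} if $\|x\|^{2k}$ is a polynomial for some integer $k\geq1$. A norm $\|\cdot\|'$ is \emph{$\ve$-close} to $\|\cdot\|$ if $(1+\ve)^{-1}\|\cdot\|\le\|\cdot\|'\le(1+\ve)\|\cdot\|$.

\begin{theorem}\label{teo1}
Let $\|\cdot\|$ be a polynomial norm on $\R^d$ and let $0<n<d$ be an integer. There is $\ve_0>0$, depending only on $n$ and $\|\cdot\|$, with the following property. If an $n$-dimensional AD-regular measure satisfies {\rm WCD($\ve_0$)} for some norm which is $\ve_0$-close to $\|\cdot\|$, then it is uniformly rectifiable.

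Consequently, there is an open and dense set of norms on $\R^d$, containing all polynomial norms, for which the WCD is equivalent to uniform rectifiability for every $0<n<d$.
\end{theorem}

Only one value of $\ve$ is used, and it does not depend on the AD-regularity constant. The same method gives Preiss' theorem for these norms, and it extends Tolsa's theorem on the Lipschitz pieces of uniform measures \cite[Theorem 1.2]{To}.

\begin{theorem}\label{teo2}
In Theorem \ref{teo1}, $\ve_0$ can be chosen so that the following holds for every norm $\ve_0$-close to $\|\cdot\|$, with balls $K'(x,r)$.
\begin{itemize}
\item[(a)] If a Radon measure $\mu$ satisfies
$$0<\limsup_{r\to0}\frac{\mu(K'(x,r))}{r^n}\le(1+\ve_0)\liminf_{r\to0}\frac{\mu(K'(x,r))}{r^n}<\infty\quad\text{$\mu$-a.e.,}$$
then $\mu$ is $n$-rectifiable.
\item[(b)] Every $n$-uniform measure for that norm has big pieces of Lipschitz graphs.
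\end{itemize}
\end{theorem}

Our proof does not go through the rigidity of flat measures. The support of a uniform measure for a polynomial norm is an analytic set, and hence a cycle mod $2$. The main point, Proposition \ref{propparity}, is that this cycle has odd degree over a plane whenever the measure is close to the flat measure on that plane. Intersection numbers are therefore continuous under weak convergence. This allows us to carry them from one scale to the next without loss, and so to find big projections. The continuity statement is analogous to a theorem of White for varifolds \cite{Wh}. Our proof of it borrows the Hilbert--Samuel function and the idea of maximal contact from the resolution of singularities \cite{Hi}.

By a different argument we settle the question of the dimension for all norms.

\begin{theorem}\label{teo3}
Let $\|\cdot\|$ be any norm on $\R^d$ and let $\alpha>0$.
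\begin{itemize}
\item[(a)] If $\mu$ is a non-zero Radon measure and $\lim_{r\to0}r^{-\alpha}\mu(K(x,r))$ exists in $(0,\infty)$ for $\mu$-a.e.\ $x$, then $\alpha$ is an integer, and $\mu$ has a flat tangent measure at $\mu$-a.e.\ point.
\item[(b)] If a non-zero $\alpha$-dimensional AD-regular measure satisfies the WCD, with $\alpha$ in place of $n$, then $\alpha$ is an integer.
\end{itemize}
\end{theorem}

We do not know whether Theorems \ref{teo1} and \ref{teo2} hold for every norm. In particular, we do not know whether the $\ell^\infty$ norm belongs to our open set. Polynomiality is used only in Lemmas \ref{lemanalytic} and \ref{lemD} and in the smoothness of the kernel $\vphi$ below.

\section{Preliminaries}

The letters $c,C$ denote positive constants which may change from line to line. The orthogonal projection onto a subspace $V$ is denoted by $\pi_V$. For a ball $B$ and closed sets $A,A'$, put
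$$d_B(A,A')=\sup_{x\in A\cap B}\dist(x,A')+\sup_{x\in A'\cap B}\dist(x,A),$$
where $\sup\varnothing=0$.

\subsection{Weak convergence and uniform measures}
In this subsection the norm is arbitrary. If $\nu$ is $\alpha$-uniform, so is $\nu_{x,r}$, defined by $\nu_{x,r}(F)=r^{-\alpha}\nu(x+rF)$.

\begin{lemma}\label{lemcomp}
Let $\|\cdot\|_i\to\|\cdot\|$ be norms with balls $K_i$, and let $R_i\to\infty$. Let $A_i$ be closed sets which meet a fixed ball, and let $\sigma_i$ be Radon measures supported in $A_i$ with
$$\sup\bigl\{|\sigma_i(K_i(y,t))-t^\alpha|:\ y\in A_i\cap K_i(0,R_i),\ 0<t<R_i\bigr\}\to0.$$
Then a subsequence of $\sigma_i$ converges weakly to an $\alpha$-uniform measure $\nu$ for $\|\cdot\|$, and along it $d_B(A_i,\supp\nu)\to0$ for every ball $B$.
\end{lemma}

\begin{proof}
The $\sigma_i$ are locally uniformly bounded, so we may assume that $\sigma_i\to\nu$. Suppose that $y_i\in A_i$ and $y_i\to y$ along a subsequence. Comparing $K(y,t)$ with $K_i(y_i,t\pm\delta)$ and letting $\delta\to0$, we get $\nu(K(y,t))=t^\alpha$ for all $t$. In particular $y\in\supp\nu$. Conversely, each point of $\supp\nu$ is a limit of points of $A_i$.
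\end{proof}

Thus the $\alpha$-uniform measures together with $0$ form a compact metrizable set, in which weak convergence implies local Hausdorff convergence of the supports.

Let $\NN_A(\eta)$ be the set of $(x,r)\in A\times(0,\infty)$ such that $d_{B(x,r)}(A,\supp\nu)\le\eta r$ for some $n$-uniform measure $\nu$ for $\|\cdot\|$. We write $G'_A(\ve)$ for the set $G_A(\ve)$ defined with a second norm $\|\cdot\|'$.

\begin{lemma}\label{lemapprox}
For each $\eta>0$ there are $L\ge1$ and $\ve>0$ such that, if $\|\cdot\|'$ is $\ve$-close to $\|\cdot\|$ and $(x,Lr)\in G'_A(\ve)$, then $(x,r)\in\NN_A(\eta)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $x=0$, $r=1$, $L=i$ and $\ve=i^{-n-1}$. This contradicts Lemma \ref{lemcomp}.
\end{proof}

For an $n$-plane $P$, let $\lambda_P$ be the multiple of $\HH^n\rest P$ which is $n$-uniform. These are the flat measures.

\begin{lemma}\label{lemplane}
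An $n$-uniform measure $\nu$ supported in an $n$-plane $P$ equals $\lambda_P$.
\end{lemma}

\begin{proof}
By differentiation, $\nu=\lambda_P\rest\supp\nu$. Hence $\lambda_P(K(x,r)\setminus\supp\nu)=0$ for $x\in\supp\nu$ and all $r$, and so $\supp\nu=P$.
\end{proof}

\subsection{Intersection numbers}
Put $m=d-n$. All chains are singular chains with coefficients in $\Z/2$, and affine simplices may be degenerate.

Let $E\subset\R^d$ be a closed real analytic set of dimension at most $n$. By a theorem of Borel and Haefliger \cite{BH}, $E$ has a fundamental class in the Borel--Moore group $H_n(E;\Z/2)$. It restricts to the fundamental class on each open part of $E$ which is an $n$-manifold. By duality it defines an element of $H^m(\R^d,\R^d\setminus E;\Z/2)$. So each $m$-chain $c$ with $\partial c$ in $\R^d\setminus E$ has an intersection number $\iota(E,c)\in\Z/2$, with the following properties.
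\begin{itemize}
\item[(I1)] $\iota(E,c)$ is additive in $c$. It vanishes if $c$ misses $E$ or is a boundary, and it does not change when $\partial c$ is moved by a homotopy in $\R^d\setminus E$.
\item[(I2)] Let $c$ be a flat $m$-disc or a non-degenerate $m$-simplex. If, near each point of $c\cap E$, the set $E$ is a smooth $n$-manifold transversal to $c$, then $\iota(E,c)$ is the parity of $\#(c\cap E)$.
\end{itemize}
By stratification and Sard's theorem, the hypothesis of (I2) holds for almost every translate of $c$. Hence, for an affine simplex $c$, the number $\iota(E,c)$ depends only on the part of $E$ in a neighborhood of $c$.

\subsection{The $\mu$-cubes and uniform rectifiability}
Let $\mu$ be $n$-dimensional AD-regular and $E=\supp\mu$. We use the lattice $\DD=\bigcup_j\DD_j$ of David \cite[Appendix 1]{Da}. The $\DD_j$ are nested partitions of $E$, and each cube is labelled by its generation. A cube $Q\in\DD_j$ has side length $\ell(Q)=2^{-j}\ge\diam Q$ and a center $z_Q\in Q$, with
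$$E\cap B(z_Q,c_2\ell(Q))\subset Q,\qquad 0<c_2<1.$$
The cubes have small boundaries: for $0<t<1$, the points of $E$ within distance $t\ell(Q)$ of both $Q$ and $E\setminus Q$ have measure at most $Ct^c\mu(Q)$. We put $B_Q=B(z_Q,3\ell(Q))$. A family $\FF\subset\DD$ is Carleson if $\sum_{Q\in\FF,\,Q\subset R}\mu(Q)\le C\mu(R)$ for all $R\in\DD$.

For a closed set $A$, let $b\beta_A(B(x,r))=r^{-1}\inf_Pd_{B(x,r)}(A,P)$, the infimum being over all $n$-planes. We need two known results. In both, the constants of the conclusion depend only on those of the hypothesis.

\begin{theorem}[{\cite[Chapter II.2]{DS2}}]\label{teobwgl}
An AD-regular measure with support $E$ is uniformly rectifiable if and only if $\{Q\in\DD:b\beta_E(B_Q)>\kappa\}$ is a Carleson family for every $\kappa>0$. Equivalently, $\{(x,r):b\beta_E(B(x,r))>\kappa\}$ is a Carleson set for every $\kappa>0$.
\end{theorem}

A set $\Gamma$ has \emph{plenty of big projections} if there is $\delta>0$ such that, for all $x\in\Gamma$ and $r>0$, the inequality $\HH^n(\pi_V(\Gamma\cap B(x,r)))\ge\delta r^n$ holds for all $V$ in some ball of radius $\delta$ of the Grassmannian $G(d,n)$.

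\begin{theorem}[Orponen \cite{Or}]\label{teoorp}
If $\Gamma$ is closed and has plenty of big projections, and $\HH^n\rest\Gamma$ is AD-regular, then $\Gamma$ has big pieces of Lipschitz graphs. In particular it is uniformly rectifiable.
\end{theorem}

\section{Uniform measures for polynomial norms}

In this section and the next one, $N(x)=\|x\|^{2k}$ is a polynomial, $0<n<d$ is an integer, and $\UU$ is the set of $n$-uniform measures for $\|\cdot\|$. Put $\vphi=e^{-N}$. For $\nu\in\UU$ we have
\begin{equation}\label{eqconst}
\vphi*\nu=c_0:=\int_0^\infty ne^{-t^{2k}}t^{n-1}\,dt\qquad\text{on $\supp\nu$.}
\end{equation}
The function $\vphi$ is a Schwartz function, and $\nu(K(x,r))\le(2r)^n$ for all $x\in\R^d$. So each derivative of $\vphi*\nu$ is bounded uniformly in $\nu$, and $\nu_i\to\nu$ implies $\vphi*\nu_i\to\vphi*\nu$ in $C^\infty_{loc}$.

\subsection{Analyticity}
The first lemma is the argument of Kirchheim and Preiss \cite{KiP}.

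\begin{lemma}\label{lemanalytic}
If $\nu\in\UU$, then $E=\supp\nu$ is a real analytic set of dimension $n$. The points near which $E$ is a smooth $n$-manifold are dense in $E$.
\end{lemma}

\begin{proof}
For integers $j\geq1$, the function $u_j=e^{-jN}*\nu-c_0j^{-n/(2k)}$ extends to an entire function on $\mathbb C^d$ and vanishes on $E$. If $x\notin E$, then $e^{-jN}*\nu(x)$ decays exponentially in $j$, so $u_j(x)\ne0$ for large $j$. Thus $E$ is the real zero set of $\sum_ja_ju_j^2$, where the $a_j>0$ are so small that the series converges locally uniformly in $\mathbb C^d$. Since $\nu$ is comparable to $\HH^n\rest E$, the strata of $E$ have dimension at most $n$, and those of dimension $n$ are dense.
\end{proof}

Until the end of Subsection \ref{secparity} we fix an $n$-plane $P$ through $0$, and we put $Y=P^\perp$. Let $\Phi=\vphi*\lambda_P$ and $D=c_0-\Phi$. Both functions are invariant under translations along $P$, and $D=0$ on $P$.

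\begin{lemma}\label{lemD}
We have $D\ge0$. There is an integer $s$ such that, for every $e\in Y\setminus\{0\}$, the function $t\mapsto D(te)$ vanishes at $0$ to order at most $s$.
\end{lemma}

\begin{proof}
By Pr\'ekopa's theorem \cite{Pre}, marginals of log-concave functions are log-concave. So $\Phi$ is log-concave, and since it is even, $\Phi\le\Phi(0)=c_0$. The function $D(te)$ is real analytic and tends to $c_0$ as $t\to\infty$, so its order at $0$ is finite. This order is upper semicontinuous in $e$, and hence bounded on the unit sphere of $Y$.
\end{proof}

\subsection{Uniform measures in a slab}
For the Euclidean norm, much stronger forms of the next lemma are found in \cite{Pr} and \cite{Pi}.

\begin{lemma}\label{lemslab}
Suppose that $\nu\in\UU$ and that $\supp\nu$ is at finite Hausdorff distance from $P$. Then there are $u_l\in P$ and $a\in Y$ such that $\nu_{u_l+a,1}\to\lambda_P$.
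\end{lemma}

\begin{proof}
The closure of $\{\nu_{v,1}:v\in P\}$ is a compact subset of $\UU$, invariant under translations along $P$. Let $\Omega$ be a minimal non-empty closed invariant subset of it, so that every orbit is dense in $\Omega$. The compact set $S=\overline{\pi_Y(\supp\sigma)}$ is then the same for all $\sigma\in\Omega$. By Lemma \ref{lemplane}, it suffices to show that $S$ is a single point.

First we claim that a polynomial $q$ which vanishes on $\supp\sigma$, for some $\sigma\in\Omega$, vanishes on $P+S$. Fix $z_0\in S$ and $\delta>0$. The set $\{\sigma'\in\Omega:\sigma'(B(z_0,\delta))>0\}$ is open and non-empty, so finitely many of its translates cover $\Omega$. Hence, for each $e\in P$ and each integer $l$, there is a point $v_l+z_l\in\supp\sigma$ with $v_l\in P$, $z_l\in S$,
$$|v_l-le|\le C(\delta)\qquad\text{and}\qquad|z_l-z_0|\le\delta.$$
Write $q(v+z)=\sum_{j\le p}q_j(v,z)$, with $q_j$ homogeneous of degree $j$ in $v$. Dividing the equation $q(v_l+z_l)=0$ by $l^p$, and letting $l\to\infty$ and then $\delta\to0$, we find $q_p(e,z_0)=0$. So $q_p$ vanishes on $P+S\supset\supp\sigma$. We subtract it from $q$, and the claim follows by induction on $p$.

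It follows that there is $C_1$ such that
\begin{equation}\label{eqremez}
\sup_S|q|\le C_1\sup_{B(0,C_1)\cap\supp\sigma}|q|\qquad\text{for all $\sigma\in\Omega$ and $\deg q\le s$.}
\end{equation}
Indeed, neither side changes if we add to $q$ a polynomial which vanishes on $P+S$. So we may take $q$ of norm $1$ in a fixed complement of the space of such polynomials. A limit of counterexamples with $C_1\to\infty$ would then contradict the claim.

Fix $\sigma\in\Omega$ and set $f_R(x)=(\vphi*\sigma_{0,R})(x/R)-c_0$. This function vanishes on $\supp\sigma$, and $|\nabla^{s+1}f_R|\le CR^{-s-1}$. For $v\in P$, apply \eqref{eqremez} to $\sigma_{v,1}$ and to the Taylor polynomial of degree $s$ of $f_R(v+\cdot)$. We obtain
\begin{equation}\label{eqfR}
|f_R|\le CR^{-s-1}\qquad\text{on $P+S$.}
\end{equation}
Let $P_L=P\cap B(0,L)$. The images under $\pi_Y$ of the measures $\lambda_P(P_L)^{-1}\,\sigma\rest(P_L+Y)$ have bounded mass. Along some sequence $L\to\infty$ they converge to a measure $\theta$ on $S$. We average $f_R(v+z)$ over $v\in P_L$ and let $L\to\infty$. The boundary terms disappear because $\vphi$ decays rapidly, and \eqref{eqfR} gives
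$$\int\Phi\Bigl(\frac{z-z'}R\Bigr)\,d\theta(z')=c_0+O(R^{-s-1})\qquad\text{for $z\in S$.}$$
Letting $R\to\infty$ shows that $\theta(S)=1$. Therefore
$$\int R^sD\Bigl(\frac{z-z'}R\Bigr)\,d\theta(z')\to0\qquad\text{as $R\to\infty$.}$$
By Lemma \ref{lemD}, the integrand is non-negative, and its lower limit is positive when $z'\ne z$. By Fatou's lemma, $\theta=\delta_z$. Since $z\in S$ was arbitrary, $S$ is a point.
\end{proof}

\subsection{The parity of a nearly flat uniform measure}\label{secparity}
Let $\Delta$ be the closed unit ball of $Y$.

\begin{propo}\label{propparity}
If $\nu_i\in\UU$ and $\nu_i\to\lambda_P$, then $\iota(\supp\nu_i,\Delta)=1$ for all large $i$.
\end{propo}

\begin{proof}
For a sequence $\vec\nu=(\nu_i)$ in $\UU$, write $E_i=\supp\nu_i$. Call the sequence \emph{even} if $\nu_i\to\lambda_P$ and $\iota(E_i,\Delta)=0$ for all large $i$. By (I1), an even sequence satisfies $\iota(E_i,v+\rho\Delta)=0$ for large $i$, for each fixed $\rho>0$ and uniformly for $v$ in bounded subsets of $P$. We assume that an even sequence exists and look for a contradiction.

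Let $\LL(\vec\nu)$ be the vector space of all $C^\infty_{loc}$ limits of functions $w_i\in C^\infty(\R^d)$ with $w_i=0$ on $E_i$. Let $J_jw$ be the Taylor polynomial of degree $j$ of $w$ at $0$, and put $J_{-1}w=0$. With $s$ as in Lemma \ref{lemD}, choose an even sequence which maximizes the bounded integer
$$h(\vec\nu)=\sum_{j=0}^s\dim J_j\LL(\vec\nu).$$

\medskip\noindent{\bf Step 1. A graded space of polynomials.}
For $0\le j\le s$, let
$$I_j=\{J_jw:\ w\in\LL(\vec\nu),\ J_{j-1}w=0\}.$$
This is a space of homogeneous polynomials of degree $j$. Put $I_{\le j}=I_0\oplus\dots\oplus I_j$ and $I=I_{\le s}$, so that $\dim J_j\LL(\vec\nu)=\dim I_{\le j}$.

If $J_{j-1}w=0$, then $t^{-j}w(t\,\cdot)\to J_jw$ as $t\to0$. So, if $t_i\to0$ slowly enough, the sequence $(\nu_i)_{0,t_i}$ is even and its space $\LL$ contains $I$. We replace $\vec\nu$ by this sequence. By the maximality of $h$, we now have
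$$I\subset\LL(\vec\nu)\qquad\text{and}\qquad J_s\LL(\vec\nu)=I.$$

Say that a linear map $M$ from $I$ to polynomials \emph{lowers degrees} if $\deg Mq<j$ for all $q\in I_j$. Maximality has the following consequence.

\smallskip
(M) \emph{Let $\vec\nu\,'$ be even, let $M$ lower degrees, and suppose that $V=\{q+Mq:q\in I\}$ is contained in $\LL(\vec\nu\,')$. Then $V=I$.}
\smallskip

Indeed, $V_j=\{q+Mq:q\in I_{\le j}\}$ is contained in $J_j\LL(\vec\nu\,')$ and has dimension $\dim I_{\le j}$. So $V_j=J_j\LL(\vec\nu\,')$ for each $j\le s$. For $q\in I_j$ we get $Mq=J_{j-1}(q+Mq)\in V_{j-1}\subset V$, and hence $q\in V$. This proves (M).

Applying (M) to the even sequence $(\nu_i)_{v,1}$ with $v\in P$, we see that $I$ is invariant under translations along $P$. Moreover,
\begin{equation}\label{eqzero}
\text{the set of common real zeros of $I$ is exactly $P$.}
\end{equation}
To see this, note that all elements of $\LL(\vec\nu)$ vanish on $P$. On the other hand, $D\in\LL(\vec\nu)$ by \eqref{eqconst}, so $J_sD\in I$. Since $I$ is graded, it contains every homogeneous component of $J_sD$. By Lemma \ref{lemD}, these have no common zero outside $P$.

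\medskip\noindent{\bf Step 2. An approximating graph.}
Give the polynomials of degree at most $s$ a scalar product for which different degrees are orthogonal. Let $\Pi$ be the orthogonal projection onto $I$. It preserves degrees and commutes with dilations.

Let $W$ be a space of smooth functions such that $w\mapsto\Pi J_s[w(x+\cdot)]$ is an isomorphism from $W$ onto $I$. Then
$$\{J_s[w(x+\cdot)]:w\in W\}=\{q+Mq:q\in I\}$$
for a unique linear map $M:I\to I^\perp$, which we call the \emph{matrix of $W$ at $x$}. Its block from degree $j$ to degree $l$ is denoted by $M^{j,l}$.

If $W=\{q+M_0q:q\in I\}$ and $M_0$ lowers degrees, then $q\mapsto\Pi[(q+M_0q)(x+\cdot)]$ is unipotent. So the matrix of $W$ exists at every $x$, lowers degrees, and depends polynomially on $x$. In particular this applies to $W=I$, whose matrix at $x$ we call $M(x)$. We have $M=0$ on $P$.

Let $H(x)$ be the sum of the blocks $M^{j,j-1}(x)$. Then $H(x)q=(1-\Pi)\partial_xq$, where $\partial_x$ is the derivative along the vector $x$. So $H$ is linear in $x$. If $H(x)=0$, then $\partial_xI\subset I$, so $I$ is invariant under translation by $x$, and $x\in P$ by \eqref{eqzero}. Thus $\ker H=P$, and there is a linear map $\Lambda$ with values in $Y$ such that
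$$\Lambda H(x)=\pi_Yx.$$

Approximate each element of a basis of $I$ by functions vanishing on $E_i$, and let $W_i$ be their span. For large $i$, the matrix $M_i(x)$ of $W_i$ exists for $|x|\le3$, and $M_i\to M$ in $C^1$ there. Let $H_i$ be the sum of the blocks $M_i^{j,j-1}$. By the implicit function theorem, there are smooth maps $g_i:P\cap\bar B(0,1)\to Y$, tending to $0$ in $C^1$, such that
\begin{equation}\label{eqgraph}
\Lambda H_i(\gamma_i(v))=0,\qquad\text{where }\gamma_i(v)=v+g_i(v).
\end{equation}
Define
$$\tau_i(v)=\max_{l<j}\,\bigl|M_i^{j,l}(\gamma_i(v))\bigr|^{1/(j-l)}.$$
Since $M=0$ on $P$, the functions $\tau_i$ tend to $0$ uniformly.

\medskip\noindent{\bf Step 3. Rescaling.}
Let $x_i=\gamma_i(v_i)$, and let $t_i>0$ be bounded, with $t_i\ge\tau_i(v_i)$. After passing to a subsequence, we may assume that $x_i$ converges and that the limits
$$M_\infty^{j,l}=\lim_{i\to\infty}t_i^{l-j}M_i^{j,l}(x_i),\qquad l<j,$$
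exist. They define a map $M_\infty:I\to I^\perp$ which lowers degrees.

For $q\in I_j$, let $w_{i,q}\in W_i$ be the function with $J_s[w_{i,q}(x_i+\cdot)]=q+M_i(x_i)q$. It converges in $C^\infty_{loc}$ to a polynomial of degree at most $j$. So its derivatives of order greater than $j$ tend to $0$ locally uniformly. Also $M_i^{j,j}(x_i)\to0$. By Taylor's formula,
\begin{equation}\label{eqresc}
t_i^{-j}w_{i,q}(x_i+t_i\,\cdot)\to q+M_\infty q\qquad\text{in $C^\infty_{loc}$.}
\end{equation}
The functions on the left vanish on the support of $(\nu_i)_{x_i,t_i}$. If $\tau_i(v_i)/t_i\to0$, then $M_\infty=0$.

We deduce that there is $C_2$ such that, for large $i$ and all $v\in P$ with $|v|\le1$,
\begin{equation}\label{eqtube}
\dist(\gamma_i(v),E_i)\le C_2\tau_i(v),\qquad E_i\cap(v+\Delta)\subset\bar B(\gamma_i(v),C_2\tau_i(v)).
\end{equation}
If the first assertion fails, there are points $x_i=\gamma_i(v_i)$ such that $t_i=\dist(x_i,E_i)$ satisfies $\tau_i(v_i)/t_i\to0$ along a subsequence. By \eqref{eqresc} and \eqref{eqzero}, a limit of $(\nu_i)_{x_i,t_i}$ is an element of $\UU$ supported in $P\setminus B(0,1)$. This contradicts Lemma \ref{lemplane}. If the second assertion fails at points $y_i\in E_i\cap(v_i+\Delta)$, take $t_i=|y_i-x_i|$. A limit of $(y_i-x_i)/t_i$ is then a unit vector of $Y$ at which $I$ vanishes, contrary to \eqref{eqzero}.

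\medskip\noindent{\bf Step 4. Choice of a point and a scale.}
Suppose that $\tau_i$ vanishes on $\{|v|\le1/2\}$ for some large $i$. By \eqref{eqtube}, $E_i$ coincides near $\Delta$ with the graph of $g_i$. Then $\iota(E_i,\Delta)=1$ by (I2), which is excluded.

Let $L_i=(\max\tau_i)^{-1/2}$, so that $L_i\to\infty$. Start from a point $v$ with $|v|\le1/2$ and $\tau_i(v)>0$. Whenever there is $v'$ with $|v'-v|\le L_i\tau_i(v)$ and $\tau_i(v')>2\tau_i(v)$, move to $v'$. This process stops, and the total displacement is at most $2L_i\max\tau_i\to0$. We obtain points $v_i$ with $|v_i|\le3/4$ such that
\begin{equation}\label{eqpick}
t_i:=\tau_i(v_i)>0,\qquad\tau_i(v_i+t_iv)\le2t_i\quad\text{for $v\in P$, $|v|\le L_i$.}
\end{equation}
Apply Step 3 with these $t_i$ and with $x_i=\gamma_i(v_i)$. Put $V=\{q+M_\infty q:q\in I\}$, and let $H_\infty$ be the sum of the blocks $M_\infty^{j,j-1}$. By the definition of $t_i$ and by \eqref{eqgraph},
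\begin{equation}\label{eqnontriv}
M_\infty\ne0\qquad\text{and}\qquad\Lambda H_\infty=0.
\end{equation}

Fix $v\in P$. The points $y_i=(\gamma_i(v_i+t_iv)-x_i)/t_i$ tend to $v$, because $\nabla g_i\to0$. The matrix at $y_i$ of the space $\{w(x_i+t_i\,\cdot):w\in W_i\}$ has blocks $t_i^{l-j}M_i^{j,l}(\gamma_i(v_i+t_iv))$. For $l<j$ these are bounded by $2^s$, by \eqref{eqpick}. By \eqref{eqresc}, they converge to the blocks of the matrix of $V$ at $v$. That matrix is thus a bounded polynomial function of $v\in P$, and so it is constant. Hence \emph{$V$ is invariant under translations along $P$.}

\medskip\noindent{\bf Step 5. Conclusion.}
By \eqref{eqtube} and \eqref{eqpick}, a subsequence of $(\nu_i)_{x_i,t_i}$ converges to some $\nu\in\UU$ whose support is at Hausdorff distance at most $2C_2$ from $P$. Take $u_l$ and $a$ as in Lemma \ref{lemslab}, and set
$$\nu'_l=(\nu_i)_{x_i+t_i(u_l+a),\,t_i},\qquad i=i(l).$$
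If $i(l)\to\infty$ fast enough, then $\nu'_l\to\lambda_P$. By \eqref{eqresc} and the invariance of $V$, we can also ensure that $\LL(\vec\nu\,')$ contains the translate $V(a+\cdot)$.

We check that $\vec\nu\,'$ is even. We may assume that $|u_l|\le L_i$ and $|g_i(v_i+t_iu_l)-g_i(v_i)|\le t_i$. In the coordinates of $\nu'_l$, the disc $v_i+t_iu_l+\Delta$ becomes a disc $\Delta_l\subset Y$ which contains $\Delta$, and $\iota(\supp\nu'_l,\Delta_l)=0$. By \eqref{eqtube} and \eqref{eqpick}, the sets $\Delta_l\cap\supp\nu'_l$ are uniformly bounded. Since $\nu'_l\to\lambda_P$, they lie in $\frac12\Delta$ for large $l$. Hence $\iota(\supp\nu'_l,\Delta)=0$.

Now (M) gives $V(a+\cdot)=I$, that is, $M_\infty=M(-a)$. So $0=\Lambda H_\infty=\Lambda H(-a)=-a$. It follows that $M_\infty=M(0)=0$, which contradicts \eqref{eqnontriv}.
\end{proof}

\subsection{Stability of the intersection numbers}

\begin{lemma}\label{lemcont}
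Let $\nu_i\to\nu$ in $\UU\cup\{0\}$, with supports $E_i$ and $E$. If $c$ is an affine $m$-simplex whose boundary misses $E$, then $\iota(E_i,c)=\iota(E,c)$ for large $i$.
\end{lemma}

\begin{proof}
After a small perturbation, we may assume that $c$ is as in (I2). For large $i$, the set $c\cap E_i$ lies in small discs $c\cap\bar B(x,\rho)$ around the finitely many points $x\in c\cap E$. It suffices to show that each such disc has intersection number $1$ with $E_i$ for large $i$.

Suppose that this number is $0$ along a subsequence. The same is then true, for large $i$, for each smaller fixed radius. By Lemma \ref{lemplane}, $\nu_{x,\rho}\to\lambda_P$ as $\rho\to0$, where $P$ is the tangent plane of $E$ at $x$. So we may choose $\rho_i\to0$ slowly, with $(\nu_i)_{x,\rho_i}\to\lambda_P$ and $\iota(E_i,c\cap\bar B(x,\rho_i))=0$. After rescaling, these discs become one fixed disc transversal to $P$. Its boundary is homotopic in $\R^d\setminus P$ to the unit sphere of $P^\perp$. This contradicts Proposition \ref{propparity}.
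\end{proof}

\begin{lemma}\label{lemstable}
\begin{itemize}
\item[(a)] For each $t>0$ there is $\eta'>0$ with the following property. Let $E,E'$ be supports of measures in $\UU\cup\{0\}$ with $d_{B(0,2)}(E,E')\le\eta'$. If $c\subset B(0,1)$ is an affine $m$-simplex with $\dist(\partial c,E)\ge t$, then $\iota(E,c)=\iota(E',c)$.
\item[(b)] There is $0<\tau_1<1/10$ such that, if $\nu\in\UU$ and $\dist(0,\supp\nu)\le1/100$, then some non-degenerate $m$-simplex $c\subset B(0,1/10)$ satisfies $\dist(\partial c,\supp\nu)\ge\tau_1$ and $\iota(\supp\nu,c)=1$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take counterexamples with $\eta'\to0$, and pass to limits of the measures and of the simplices. The two limiting supports agree in $B(0,2)$, so they have the same intersection number with the limiting simplex. This contradicts Lemma \ref{lemcont} and (I1).

For (b), given $\nu$, take a small simplex which crosses $\supp\nu$ once, transversally, at a smooth point in $B(0,1/20)$. By Lemma \ref{lemcont}, the same simplex works for all measures near $\nu$. We conclude by compactness.
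\end{proof}

\section{The weak constant density condition implies uniform rectifiability}

\subsection{Big projections}

\begin{propo}\label{propproj}
There are $\eta,\tau>0$, depending only on $n$ and $\|\cdot\|$, with the following property. Let $A$ be closed and $(x_0,r_0)\in\NN_A(\eta)$. Let $F$ be the union of $A\cap B(x_0,r_0)$ and of all balls $B(x,r)$ with
$$x\in A\cap B(x_0,r_0),\qquad r\le r_0,\qquad(x,r)\notin\NN_A(\eta).$$
Then, for all $V$ in some ball of radius $\tau$ of $G(d,n)$, the set $\pi_V(F)$ contains a ball of $V$ of radius $\tau r_0$.
\end{propo}

\begin{proof}
Assume that $x_0=0$ and $r_0=1$. Let $E_0$ be the support of a measure in $\UU$ with $d_{B(0,1)}(A,E_0)\le\eta$. Take the simplex $c$ given by Lemma \ref{lemstable}(b), and let $b$ be its barycenter. Let $V$ be $\tau$-close to the orthogonal complement of the direction of $c$, and let $w\in V$ be $\tau$-close to $\pi_Vb$. Let $T$ be the orthogonal projection of $c$ onto the fiber $\pi_V^{-1}(w)$. If $\tau$ is small, then
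$$T\subset B(0,1/5),\qquad\dist(\partial T,E_0)\ge\tau_1/2,\qquad\iota(E_0,T)=1.$$
It suffices to show that $T$ meets $F$. Suppose that it does not. Then $\dist(T,A)>0$, and for small $\eta$ we have $\dist(\partial T,A)\ge\tau_1/4$.

Put $\rho_j=2^{-j}\tau_1/1000$, and choose $J$ with $100\rho_J<\dist(T,A)$. For $0\le j\le J$, let $X_j$ be a maximal $\rho_j$-separated subset of $T$. We regard the $X_j$ as disjoint sets of vertices. Each $p\in X_j$ has a \emph{model} $E_p$, which is the support of a measure in $\UU\cup\{0\}$ with
\begin{equation}\label{eqmodel}
d_{B(p,50\rho_j)}(A,E_p)\le100\,\eta\rho_j.
\end{equation}
Indeed, if $A$ misses $B(p,50\rho_j)$, we take $E_p=\varnothing$. If this ball contains a point $x\in A$, then $B(x,100\rho_j)$ meets $T$. So $(x,100\rho_j)\in\NN_A(\eta)$, and this provides $E_p$.

A \emph{cell of level $j$} is a tuple of vertices of $X_j\cup X_{j+1}$, with repetitions allowed, of diameter at most $4\rho_j$. We will move each $p\in X_j$ to a point $p'\in B(p,\rho_j)$. For a cell $S$, let $S'$ be the affine simplex spanned by the moved vertices, and let $\rho(S)$ be the least $\rho_j$ such that $S$ has a vertex in $X_j$.

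\medskip\noindent{\bf Claim.} \emph{There are $t_1>\dots>t_m>0$, depending only on $n$ and $\|\cdot\|$, such that for small $\eta$ the points $p'$ can be chosen with $\dist(S',A)\ge t_l\,\rho(S)$ for every cell $S$ with $l\le m$ distinct vertices.}
\medskip

We place the vertices one at a time, so that the inequality holds for each cell whose vertices have all been placed. A vertex $p$ belongs to a bounded number of vertex sets of cells. Consider one of them, $S$, with $l$ vertices, all placed except $p$. Write $\rho=\rho(S)$. By \eqref{eqmodel}, the part of $A$ within distance $10\rho$ of $p$ can be covered by $Ct^{-n}$ balls of radius $t\rho$, for $\eta\le t\le1$.

If $l=1$, the forbidden positions of $p'$ therefore have volume at most $Ct_1\rho^d$. Let $l\ge2$ and $t_l\le t_{l-1}/2$. If $p'$ is forbidden, then
$$|(1-\lambda)y+\lambda p'-x|<t_l\rho$$
for some $x\in A$, $y\in(S\setminus\{p\})'$ and $\lambda\in[0,1]$. Since $|y-x|\ge t_{l-1}\rho$, we have $\lambda\ge ct_{l-1}$. So $p'$ lies within distance $Ct_l\rho/t_{l-1}$ of $\lambda^{-1}(x-(1-\lambda)y)$. The set of parameters $(x/\rho,y/\rho,\lambda)$ is covered by $Ct_l^{-n-(l-2)-1}\le Ct_l^{1-d}$ balls of radius $t_l$. Hence the forbidden positions have volume at most $C(t_{l-1})\,t_l\rho^d$.

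Choosing $t_1\gg\dots\gg t_m\ge\eta$, we see that the forbidden positions do not fill the ball available for $p'$. This proves the claim.

\medskip
For a cell $S$ with $m+1$ entries, set $\iota(S)=\iota(E_p,S')$, where $p$ is a vertex of $S$. By the claim, $\partial S'$ is at distance at least $t_m\rho(S)$ from $A$. By \eqref{eqmodel} and Lemma \ref{lemstable}(a), for small $\eta$ the number $\iota(S)$ is defined and independent of $p$. For the same reason, all faces of a cell $S$ with $m+2$ entries can be evaluated with a single model. Extending $\iota$ additively, we get $\iota(\partial S)=0$ for such cells, by (I1).

Triangulate $T$ with mesh at most $\rho_J$ and order the vertices. Let $\xi$ be the sum of the $m$-simplices. Let $f_j$ send each vertex of the triangulation to a nearest point of $X_j$. The prism operator
$$\mathcal P_j(a_0,\dots,a_l)=\sum_{i=0}^l(f_ja_0,\dots,f_ja_i,f_{j+1}a_i,\dots,f_{j+1}a_l)$$
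produces cells of level $j$, and
$$\partial\mathcal P_j\xi=f_j\xi+f_{j+1}\xi+\mathcal P_j\partial\xi.$$
The vertices in $\mathcal P_j\partial\xi$ lie within distance $\rho_j$ of $\partial T$, so their models are empty. It follows that $\iota(f_j\xi)=\iota(f_{j+1}\xi)$ for $0\le j<J$.

All vertices of $X_J$ have empty models, so $\iota(f_J\xi)=0$. On the other hand, for small $\eta$, Lemma \ref{lemstable}(a) lets us evaluate all cells of $f_0\xi$ with $E_0$. The boundary of $(f_0\xi)'$ is homotopic to $\partial T$ within the $3\rho_0$-neighborhood of $\partial T$. Hence $\iota(f_0\xi)=\iota(E_0,T)=1$, a contradiction.

All the restrictions placed on $\eta$ depend only on $n$ and $\|\cdot\|$.
\end{proof}

From now on $\eta$ is the constant of Proposition \ref{propproj}, and $L,\ve$ are given by Lemma \ref{lemapprox} for this $\eta$. The norm $\|\cdot\|'$ is $\ve_0$-close to $\|\cdot\|$, where $\ve_0\le\ve$ will be chosen small.

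\subsection{Proof of Theorem \ref{teo1}}
We approximate the support on each tree of cubes by an auxiliary set, a familiar device in this subject; compare \cite{DS2} and \cite{AV}.

Let $\mu$ satisfy WCD($\ve_0$) for $\|\cdot\|'$, and let $E=\supp\mu$. Call $Q\in\DD$ \emph{bad} if $(x,r)\notin\NN_E(\eta)$ for some $x\in Q$ and some $r\in(\ell(Q)/2,\ell(Q)]$. In this case $(x,Lr)\notin G'_E(\ve)$. Let $C_3$ be a large constant, depending only on $\|\cdot\|$, and take $\ve_0\le(4C_3)^{-n}\ve$. Then $(x',r')\notin G'_E(\ve_0)$ whenever $x'\in Q$ and $C_3L\ell(Q)\le r'\le2C_3L\ell(Q)$. So the bad cubes form a Carleson family.

Fix a large integer $j_0$. For a cube $R$ of generation less than $j_0$, let $\Stop(R)$ consist of the maximal proper descendants of $R$ which are bad or belong to $\DD_{j_0}$. This is a finite partition of $R$. Let $\Tree(R)$ consist of $R$ and those descendants of $R$ which are proper ancestors of a cube in $\Stop(R)$.

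Each descendant of a cube $R_0$ of generation less than $j_0$ belongs to $\Tree(R)$, where $R=R_0$ or $R$ is a bad descendant of $R_0$. By Theorem \ref{teobwgl}, it is thus enough to show that
\begin{equation}\label{eqtree}
\sum_{Q\in\Tree(R):\ b\beta_E(B_Q)>\kappa}\mu(Q)\le C(\kappa)\,\mu(R)
\end{equation}
for every $\kappa>0$, with $C(\kappa)$ independent of $R$ and $j_0$.

For $S\in\Stop(R)$, let $\Sigma_S$ be the union of the closed $n$-discs with center $z_S$ and radius $c_2\ell(S)/10$ which are parallel to the coordinate $n$-planes. By the Cauchy--Binet formula,
\begin{equation}\label{eqcross}
\HH^n(\pi_V\Sigma_S)\ge c\,\ell(S)^n\qquad\text{for every $V\in G(d,n)$.}
\end{equation}
Take an $n$-plane $P_R$ at distance $10\ell(R)$ from $z_R$, and put
$$\Gamma=P_R\cup\bigcup_{S\in\Stop(R)}\Sigma_S.$$
The balls $B(z_S,c_2\ell(S)/2)$ are disjoint, and $\HH^n(\Sigma_S)\approx\mu(S)$. It follows that $\HH^n(\Gamma\cap B(x,r))\le Cr^n$ for every ball.

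We show that $\Gamma$ has plenty of big projections. Let $x\in\Gamma$ and $r>0$. If $x\in P_R$ or $r\geq\ell(R)$, a large piece of $\Gamma\cap B(x,Cr)$ lies in $P_R$. If $x\in\Sigma_S$ and $r\le C\ell(S)$, we use a disc of $\Sigma_S$ through $x$. In the remaining case, $S$ has an ancestor $Q\in\Tree(R)\setminus\{R\}$ with $\ell(Q)\approx r$ and $\ell(Q)\le r/4$. Put $r_0=c_2\ell(Q)$.

If some stopping cube in $Q$ has side length at least $r_0$, we apply \eqref{eqcross} to it. Otherwise $(z_Q,r_0)\in\NN_E(\eta)$, and we apply Proposition \ref{propproj}. Suppose that $y\in Q$ lies in $S'\in\Stop(R)$, that $t\le r_0$, and that $(y,t)\notin\NN_E(\eta)$. Then $t\le\ell(S')$, because no cube strictly between $S'$ and $R$ is bad. So the set $F$ of the proposition is covered by the balls $B(z_{S'},2\ell(S'))$ with $S'\in\Stop(R)$ and $S'\subset Q$.

For $V$ in a ball of radius $\tau$, the projections of these balls cover a ball of radius $\tau r_0$. By the $5r$-covering lemma, we can select a subfamily with disjoint projections and $\sum\ell(S')^n\ge cr^n$. By \eqref{eqcross}, $\HH^n(\pi_V(\Gamma\cap B(x,r)))\ge cr^n$.

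Replacing $r$ by $r/C$ where necessary, we conclude that $\Gamma$ has plenty of big projections. In particular $\HH^n\rest\Gamma$ is AD-regular. By Theorem \ref{teoorp}, $\Gamma$ is uniformly rectifiable, with constants independent of $R$ and $j_0$.

It remains to compare $E$ with $\Gamma$. Fix a small $\delta>0$. For $S\in\DD$, let $\FF(S)$ be the family of cubes $Q$ such that
\begin{itemize}
\item $\ell(Q)\le\ell(S)/\delta$ and $2B_Q$ meets $S$, and
\item either $\ell(Q)\ge\ell(S)$, or $2B_Q$ meets $E\setminus S$.
\end{itemize}
By the small boundary property, $\sum_{Q\in\FF(S)}\mu(Q)\le C(\delta)\mu(S)$. So in \eqref{eqtree} we may discard the cubes of $\FF(S)$ for all $S\in\Stop(R)\cup\{R\}$.

For a remaining cube $Q\in\Tree(R)$, we have $E\cap2B_Q\subset R$, and every stopping cube which meets $2B_Q$ has side length less than $\delta\ell(Q)$. Moreover, if $\Sigma_S$ meets $\frac32B_Q$, then $S$ meets $2B_Q$. Indeed, either $z_Q\in S$, or $|z_Q-z_S|\ge c_2\ell(S)$, and the latter forces $|z_Q-z_S|\le5\ell(Q)$. Therefore
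$$d_{\frac32B_Q}(E,\Gamma)\le2\delta\,\ell(Q).$$
Suppose that $b\beta_E(B_Q)>\kappa$ and $\delta\ll\kappa$. Then $b\beta_\Gamma(B(y,r))>c\kappa$ for all $y\in\Gamma\cap B(z_Q,\ell(Q)/10)$ and $4\ell(Q)\le r\le4.2\,\ell(Q)$. These sets of pairs $(y,r)$ have bounded overlap, and their measure with respect to $d\HH^n\rest\Gamma\,dr/r$ is comparable to $\mu(Q)$. So \eqref{eqtree} follows from Theorem \ref{teobwgl} applied to $\Gamma$. This proves the first assertion of the theorem.

For the second one, note that polynomial norms are dense. Indeed, every norm is approximated by norms $(\sum_j\xi_j(x)^{2k})^{1/(2k)}$, with finitely many linear forms $\xi_j$. The required set is the interior of the union of the neighborhoods found above, with $\ve_0$ taken least over $0<n<d$.

Finally, uniform rectifiability implies the WCD for every norm. If $d_{B(x,Cr)}(E,P)\le\delta r$ for an $n$-plane $P$, push $\lambda_P\rest B(x,Cr)$ to $E$ by a Borel nearest point map. The resulting measure shows that $(x,r)\in G_E(C'\delta)$, and Theorem \ref{teobwgl} applies. \qed

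\subsection{Proof of Theorem \ref{teo2}}
We take $\ve_0\le\ve/3$. For (b), let $A$ be the support of the measure. By Lemma \ref{lemapprox}, every pair $(x,r)$ with $x\in A$ belongs to $\NN_A(\eta)$. By Proposition \ref{propproj}, $A$ has plenty of big projections, and Theorem \ref{teoorp} applies.

For (a), the density bounds give $\mu\ll\HH^n$. Suppose that $\mu$ is not rectifiable. After multiplying $\mu$ by a constant, we find $r_1>0$ and a compact purely $n$-unrectifiable set $A$ with $\mu(A)>0$ and
$$t^n\le\mu(K'(y,t))\le(1+2\ve_0)t^n\qquad\text{for $y\in A$ and $0<t<r_1$.}$$
In particular $\HH^n(A)<\infty$. Take $\sigma=\mu\rest A$ in the definition of $G'_A$, and apply Lemma \ref{lemapprox}. For $x\in A$ and small $r$, we find that
\begin{equation}\label{eqhole}
(x,r)\notin\NN_A(\eta)\quad\Longrightarrow\quad\mu(B(x,CLr)\setminus A)\ge\ve_0r^n.
\end{equation}

Choose $x_0\in A$ with $\mu(B(x_0,r)\setminus A)=o(r^n)$ as $r\to0$. By \eqref{eqhole}, $(x_0,r_0)\in\NN_A(\eta)$ for small $r_0$. Apply the $5r$-covering lemma to the enlarged balls in \eqref{eqhole}. It shows that the set $F\setminus A$ in Proposition \ref{propproj} is covered by balls whose radii $r_j$ satisfy
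$$\sum_jr_j^n\le C\mu(B(x_0,C'r_0)\setminus A)=o(r_0^n).$$
So, taking $r_0$ small, we get $\HH^n(\pi_VA)>0$ for an open set of planes $V$. This contradicts the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat}, by which a purely $n$-unrectifiable set of finite $\HH^n$ measure has null projection onto almost every $n$-plane. \qed

\section{Uniform measures for arbitrary norms}

Now $\|\cdot\|$ is any norm and $\alpha>0$. A \emph{blow-up} of an $\alpha$-uniform measure $\sigma$ at $x\in\supp\sigma$ is a weak limit of $\sigma_{x,r_i}$ with $r_i\to0$. By Lemma \ref{lemcomp}, blow-ups exist and are $\alpha$-uniform.

We use a theorem of Preiss \cite[Theorem 14.16]{Mat}. It says that at almost every point, the set of tangent measures of a Radon measure is stable under two operations: recentering at a point of the support, and taking tangent measures at such a point.

The vanishing of the vectors $p_r$ below is a variant of the vanishing of barycenters in \cite{DM}. In place of the touching point argument used there, we blow up a divergence free matrix field, as in the theory of anisotropic varifolds \cite{DDG}.

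\begin{propo}\label{propflat}
Let $\CC$ be a non-empty family of $\alpha$-uniform measures which contains all blow-ups of its elements. Then $\alpha$ is an integer and $\CC$ contains a flat measure.
\end{propo}

\begin{proof}
Choose an element of $\CC$ whose support has an affine hull $W$ of least dimension. After a blow-up, $W$ is a linear subspace. We restrict the norm to $W$ and keep only the measures supported in $W$. So we may assume that no measure in $\CC$ is supported in an affine hyperplane of $\R^d$.

Now choose $\sigma\in\CC$ which is invariant under translations by a subspace $V$ of the largest possible dimension. All blow-ups of $\sigma$ are also invariant along $V$.

Let $f(t)=\max(1-t,0)^2$ and $\phi(z)=f(\|z\|)$. Let $\xi(z)$ be the subgradient of the norm at $z$ of least Euclidean length, and put $\psi(z)=f'(\|z\|)\,\xi(z)$. Then $\psi$ is Borel, bounded, odd and compactly supported. Since $f'\le0$, $f''\le2$ and $\|z+h\|\ge\|z\|+\xi(z)\cdot h$, we have
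\begin{equation}\label{eqsemi}
\phi(z+h)\le\phi(z)+\psi(z)\cdot h+\|h\|^2.
\end{equation}
For $x\in\supp\sigma$, uniformity gives
\begin{equation}\label{eqc}
r^{-\alpha}\int\phi\Bigl(\frac{x-y}r\Bigr)d\sigma(y)=c_*:=\int_0^1\alpha t^{\alpha-1}f(t)\,dt>0.
\end{equation}

Set $p_r(x)=\int\psi((x-y)/r)\,d\sigma(y)$. By \eqref{eqsemi} and \eqref{eqc},
$$p_r(x)\cdot(x'-x)\ge-C(r)\|x'-x\|^2\qquad\text{for $x,x'\in\supp\sigma$ with $\|x'-x\|\le r$.}$$
So every blow-up of $\sigma$ at $x$ is supported in $\{y:p_r(x)\cdot y\ge0\}$. For $\sigma$-a.e.\ $x$, this remains true after recentering the blow-up at any point of its support. The blow-up is then supported in $\{y:p_r(x)\cdot y=0\}$. Since it cannot lie in a hyperplane,
$$p_r=0\quad\text{$\sigma$-a.e., for each $r>0$.}$$

For $x\in\supp\sigma$, define a matrix $T_r(x)$ by
$$T_r(x)e=r^{-\alpha}\int(\psi(z)\cdot e)\,z\,d\sigma(y),\qquad z=\frac{x-y}r.$$
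These matrices are uniformly bounded. Let $\chi\in C_c^\infty(\R^d)$ and $e\in\R^d$. Since $p_r=0$ a.e.\ and $\psi$ is odd,
$$\iint(\chi(x)-\chi(y))\,\psi\Bigl(\frac{x-y}r\Bigr)\cdot e\,d\sigma(y)\,d\sigma(x)=0.$$
Dividing by $r^{\alpha+1}$ and using Taylor's formula, we get $\int\nabla\chi\cdot T_re\,d\sigma=O(r)$. Let $T$ be a weak-$*$ limit of $T_r$ in $L^\infty(\sigma)$, along a sequence $r\to0$. Then
$$\int\nabla\chi\cdot Te\,d\sigma=0\qquad\text{for all $\chi$ and $e$.}$$
Let $x$ be a Lebesgue point of $T$, and let $\lambda$ be a blow-up of $\sigma$ at $x$. Rescaling the last identity gives $\int\nabla\chi\cdot T(x)e\,d\lambda=0$. So $\lambda$ is invariant along the range of $T(x)$. By the choice of $V$, this range lies in $V$. Thus
\begin{equation}\label{eqtrace}
\tr(\pi_{V^\perp}T)=0\qquad\text{$\sigma$-a.e.}
\end{equation}

We now compute this trace. Since $\xi(z)\cdot z=\|z\|$,
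$$\tr T_r(x)=\int_0^1\alpha t^{\alpha-1}\,tf'(t)\,dt=-\alpha c_*.$$
Let $e\in V$ be a unit vector. Then $\sigma$ is the product of length measure on $\R e$ and a measure on $e^\perp$. On each line parallel to $e$, the function $\phi$ is Lipschitz, with derivative $\psi\cdot e$ almost everywhere. Integrating by parts on these lines and using \eqref{eqc}, we get $e\cdot T_r(x)e=-c_*$. Hence
$$\tr(\pi_{V^\perp}T_r)=-(\alpha-\dim V)\,c_*\qquad\text{for all $r$.}$$
By \eqref{eqtrace}, $\alpha=\dim V$.

Finally, write $\sigma=\lambda_V\times\sigma'$, with $\sigma'$ a measure on $V^\perp$, and let $x\in\supp\sigma$. Letting $r\to0$ in $r^{-\alpha}\sigma(K(x,r))=1$, we find $\sigma'(\{\pi_{V^\perp}x\})=1$. So $\sigma\ge\lambda_{x+V}$. These two measures give the same mass to every $K(x,r)$, and therefore they are equal.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teo3}]
In (a), at $\mu$-a.e.\ $x$ tangent measures exist and are constant multiples of $\alpha$-uniform measures; see \cite[Section 2]{DM}. For $\mu$-a.e.\ $x$, the normalized tangent measures at $x$ form a family to which Proposition \ref{propflat} applies.

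In (b), the whole of $\supp\mu\times(0,\infty)$ is not a Carleson set, so $G_{\supp\mu}(\ve)\ne\varnothing$ for every $\ve>0$. After rescaling, Lemma \ref{lemcomp} yields an $\alpha$-uniform measure. We apply Proposition \ref{propflat} to the family of all such measures.
\end{proof}

\end{document}
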